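\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\X}{\mathcal X}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[Matchings in antisymmetric $m$-schemes]{Matchings in antisymmetric $m$-schemes\\
below the logarithmic barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A homogeneous antisymmetric $m$-scheme on $n$ points is known to have a matching once $m$ exceeds a constant multiple of $\log n$. It has been an open problem whether $m=o(\log n)$ suffices. We prove that $m=O((\log\log n)^2)$ suffices. The proof adapts the method of bounding the base number of a coherent configuration by its indistinguishing number, and it uses no group theory. It follows that under GRH the algorithm of Ivanyos, Karpinski and Saxena factors a polynomial of degree $n$ over $\FF_q$ in time $n^{O((\log\log n)^2)}(\log q)^{O(1)}$. Their conjecture that a constant $m$ suffices remains open.
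\end{abstract}

\maketitle

\section{Introduction}

Let $\X$ be an $m$-scheme of degree $n$, that is, a coherent system of colorings of the tuples of at most $m$ distinct points of an $n$-element set (exact definitions are in Section~\ref{s:schemes}). It is {\it antisymmetric} if no color is preserved by a nonidentity permutation of coordinates. A {\it matching} of $\X$ is a color that two different coordinate projections map bijectively onto the same color. For $n\ge 2$, denote by $m(n)$ the least $m$ such that every homogeneous antisymmetric $m$-scheme of degree $n$ has a matching.

These notions were introduced by Ivanyos, Karpinski and Saxena~\cite{IKS} to describe the combinatorics behind Evdokimov's algorithm for factoring polynomials~\cite{Ev}. Fixing a point in an antisymmetric scheme at least halves the class containing it, and this gives
\begin{equation}\label{e:log}
m(n)\le\log n+1
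\end{equation}
(see \cite[Lemma~10]{IKS}). The {\it schemes conjecture} \cite[Conjecture~11]{IKS} asserts that $m(n)$ is bounded. In general, however, only the constant factor in~\eqref{e:log} has been improved. The best bound so far,
$$
m(n)\le\frac{2}{\log 12}\,\log n+O(1),
$$
is due to Guan~\cite{Gu} and Arora~\cite{Ar}; see also~\cite{G17}. Stronger results are known for certain prime degrees \cite{IKS,AIKS}, and Guo~\cite{G20} gained a factor $(\log\log\log\log n)^{1/3}$ for linear schemes on polynomially dense subsets of vector spaces. The problem of whether $m(n)=o(\log n)$ was left open (see the introduction of~\cite{G20}). We solve it with an exponentially smaller bound.

\begin{theorem}\label{t:main}
We have $m(n)=O((\log\log n)^2)$.
\end{theorem}

The theorem applies to any antisymmetric $m$-scheme in which two points have the same color, since one can restrict the scheme to that color. We do not prove the schemes conjecture itself, and our constants are absolute but very large.

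When the colors are the orbits of a permutation group, the conjecture was deduced in~\cite{IKS} from the fact that a primitive group of odd order has a base of size at most~$3$. Ponomarenko~\cite{P} proved the same bound for the coherent configuration of such a group. A key step there \cite[Section~8]{P} is combinatorial: if only a few points fail to distinguish any two given points, then a bounded number of points distinguish all of them. The number of such failures is the {\it indistinguishing number} of~\cite{MP}, which goes back to Babai~\cite{B} and was applied to matchings in prime degree in~\cite{AIKS}. In~\cite{P} this number is estimated from the structure of solvable linear groups.

An arbitrary $m$-scheme need not come from a group, and the indistinguishing number of a tournament can be about $n/2$. We therefore count the points with signs. The signed count turns out to be small for a spectral reason, and the conclusion that three points form a base survives in a linear form (Lemma~\ref{l:three}). This leads to the following statement, from which Theorem~\ref{t:main} is obtained by iteration. Here the {\it $a$-fibers} are the classes into which the points split when a tuple $a$ is fixed.

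\begin{theorem}\label{t:drop}
There are constants $c$ and $n_0$ with the following property. Let $\X$ be a homogeneous antisymmetric $m$-scheme of degree $n\ge n_0$ without matchings, and let $m\ge c\log\log n$. Then for some tuple $a$ of length less than $c\log\log n$ there is an $a$-fiber $\Delta$ with $1<|\Delta|<n^{12/13}$.
\end{theorem}

To prove it we assume that all fibers are either singletons or large. We then show that a certain count of fibers can be squared by fixing a bounded number of further points. The signed count does this when many fibers are pairwise not linked by a bijection of the scheme. Such fibers are found by comparing the bases of a closed set (Lemma~\ref{l:flags}). Changes of basis were used for a related purpose in~\cite{G20}, where an ambient vector space is given.

Theorem~\ref{t:main} improves the running time $(n^{\log n}\log q)^{O(1)}$ of \cite{Ev,IKS}.

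\begin{corollary}\label{c:factor}
Assume the generalized Riemann hypothesis {\rm (GRH)}. Then the algorithm of~\cite{IKS} factors any polynomial of degree $n\ge 3$ over $\FF_q$ deterministically in time $n^{O(1+(\log\log n)^2)}(\log q)^{O(1)}$.
\end{corollary}

The recent preprint~\cite{O} announces an unconditional polynomial-time factoring algorithm over prime fields, based on a zero-free region for Hecke $L$-functions. As a bound for the complexity of factoring, that result would supersede Corollary~\ref{c:factor}. We do not use it, and to our knowledge it has no bearing on~$m(n)$.

Section~\ref{s:schemes} contains the background on $m$-schemes. In Section~\ref{s:dense} we attach a closure operator to a scheme with large fibers, and in Section~\ref{s:flags} we use it to find unlinked fibers. The signed indistinguishing number is studied in Section~\ref{s:signed}. These tools are combined in Section~\ref{s:growth}, and the results stated above are proved in Section~\ref{s:proofs}.

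\medskip
{\bf Notation.} Logarithms are binary, and $\eps=1/13$.

Points are denoted by Greek letters and tuples by Latin ones. The length of a tuple $x$ is $|x|$, its entries are $x_1,x_2,\ldots$, and $xy$ is the concatenation of $x$ and~$y$. We write $x_{\le i}$, $x_{<i}$ and $x_{\ge i}$ for the obvious segments of $x$, and $x^*$ for $x$ read backwards.

The set of $s$-tuples of distinct points of $\Omega$ is $\Omega^{(s)}$, and $\pi_i$ is the map that deletes the $i$th entry. The operator norm of a matrix $A$ is $\|A\|$.

\section{$m$-schemes}\label{s:schemes}

\subsection{Definitions}
We follow~\cite{IKS}. An {\it $m$-scheme} $\X$ on a finite set $\Omega$ consists of partitions of the sets $\Omega^{(1)},\ldots,\Omega^{(m)}$ into classes called {\it colors}. Every color $P\subset\Omega^{(s)}$ with $s\ge 2$ must satisfy two conditions:
\begin{enumerate}
\item[(S1)] for each $i$, the set $\pi_i(P)$ is a color, and all its elements have the same number of $\pi_i$-preimages in $P$;
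\item[(S2)] any permutation of coordinates takes $P$ to a color.
\end{enumerate}
The number $n=|\Omega|$ is the {\it degree} of $\X$. We allow $m>n$, in which case some of the partitions are empty.

The scheme is {\it homogeneous} if $\Omega^{(1)}$ is a color. It is {\it antisymmetric} if no nonidentity permutation of coordinates takes a color to itself. A color $P$ is a {\it matching} if $\pi_i(P)=\pi_j(P)$ and $|\pi_i(P)|=|P|$ for some $i<j$. This is the original definition. The one in~\cite{AIKS} is less restrictive, so our results hold for it as well.

\subsection{Types and fibers}
Let $x,y\in\Omega^s$, where $0\le s\le m$. We write $x\equiv y$ if $x_i=x_j\Leftrightarrow y_i=y_j$ for all $i,j$, and the tuples obtained from $x$ and $y$ by deleting repeated entries have the same color. The classes of $\equiv$ are called {\it types}. Conditions (S1) and (S2) give the following properties for tuples of length at most~$m$.
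\begin{enumerate}
\item[(T1)] If $x\equiv y$, then $(x_{i_1},\ldots,x_{i_t})\equiv(y_{i_1},\ldots,y_{i_t})$ for any indices $i_1,\ldots,i_t$.
\item[(T2)] If $x\equiv y$ and $P$ is a type, then $|\{u: xu\in P\}|=|\{v: yv\in P\}|$. In particular, for each $u$ there is $v$ with $xu\equiv yv$.
\end{enumerate}

Given a tuple $a$, we write $x\equiv_a y$ if $ax\equiv ay$. This relation depends only on the set of entries of $a$, and its classes are the {\it $a$-types}. For $|a|<m$, the $a$-types of single points are the {\it $a$-fibers}. The one containing $\alpha$ is denoted by $[\alpha]_a$. A fiber is {\it nontrivial} if it has more than one point. We denote by $\Phi_a$ the set of nontrivial $a$-fibers and put
$$
\cl(a)=\{\alpha\in\Omega:\ [\alpha]_a=\{\alpha\}\}.
$$
This set contains the entries of $a$, and $\cl(a)\subset\cl(ab)$. By (T2), whether $\alpha\in\cl(a)$ depends only on the type of $a\alpha$.

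\subsection{Schemes without matchings}
The absence of matchings and of symmetries will be used in the following form.

\begin{lemma}\label{l:shift}
Let $\X$ be an antisymmetric $m$-scheme without matchings. Let $\alpha_0,\ldots,\alpha_j$ be distinct points not occurring in a tuple $a$, where $j\ge1$ and $|a|+j<m$. Then
\begin{enumerate}
\item[(1)] $(\alpha_0,\ldots,\alpha_j)\not\equiv_a(\alpha_1,\ldots,\alpha_j,\alpha_0)$;
\item[(2)] if $(\alpha_0,\ldots,\alpha_{j-1})\equiv_a(\alpha_1,\ldots,\alpha_j)$, then $\alpha_j\notin\cl(a\alpha_0\ldots\alpha_{j-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the entries of $a$ are distinct. Let $P$ be the color of $a\alpha_0\ldots\alpha_j$. Statement~(1) is antisymmetry applied to~$P$. Under the hypothesis of~(2), the projections deleting $\alpha_0$ and $\alpha_j$ take $P$ to the same color. If $\alpha_j\in\cl(a\alpha_0\ldots\alpha_{j-1})$, then the second projection is injective on $P$, and so $P$ is a matching.
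\end{proof}

Let $\Delta\in\Phi_a$. By (T1) and (T2), the $a$-types contained in the sets $\Delta^{(s)}$ form a homogeneous $(m-|a|)$-scheme on $\Delta$. We call it the {\it residue} of $\X$ at $(a,\Delta)$. Assume that the entries of $a$ are distinct, which does not change $\equiv_a$. If the color of $x$ in the residue is a matching, or is preserved by a nonidentity permutation of coordinates, then the same holds for the color of $ax$ in~$\X$. Hence any residue of an antisymmetric scheme without matchings is again antisymmetric and has no matchings.

\section{Closure in a dense scheme}\label{s:dense}

In Sections~\ref{s:dense}--\ref{s:growth} we fix a homogeneous antisymmetric $m$-scheme $\X$ of degree $n$ without matchings, with $100\le m\le n^\eps$. We assume that $\X$ is {\it dense}, that is,
\begin{equation}\label{e:dense}
|\Delta|\ge n^{1-\eps}\quad\text{for all }\Delta\in\Phi_a\text{ and all tuples $a$ with }|a|<m.
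\end{equation}
In particular, $|\Phi_a|\le n^\eps$.

A tuple is {\it short} if its length is at most $m/10$. From Lemma~\ref{l:rigid} on, the hypotheses concern short tuples only. Each tuple occurring in the proofs is composed of at most five short tuples and twenty more points. Its length is therefore at most $m-3$, so that (T1), (T2), \eqref{e:dense} and the next lemma apply to it.

\begin{lemma}\label{l:closure}
Let $|a|\le m-3$ and $\alpha\in\Omega$.
\begin{enumerate}
\item[(1)] If the entries of $b$ lie in $\cl(a)$, then $\equiv_a$ and $\equiv_{ab}$ coincide wherever both are defined.
\item[(2)] If $\beta\in\cl(a\alpha)\setminus\cl(a)$, then the $a$-type of $(\alpha,\beta)$ is the graph of a bijection $[\alpha]_a\to[\beta]_a$. In particular, $\cl(a\beta)=\cl(a\alpha)$.
\item[(3)] Distinct points of $\cl(a\alpha)\setminus\cl(a)$ lie in distinct $a$-fibers.
\item[(4)] $|\cl(a)|\le|a|\,n^\eps<n^{1-\eps}$.
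\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $x\equiv_a y$, then $xb\equiv_a yb'$ for some $b'$. Since $b'_i\equiv_a b_i$ for all $i$, we have $b'=b$.

(2) The $a$-type of $(\alpha,\beta)$ is the graph of a surjection $[\alpha]_a\to[\beta]_a$. By (T2), all its point preimages have the same size $d=|[\alpha]_{a\beta}|$. As $[\beta]_a$ is nontrivial, $d\le n/n^{1-\eps}<n^{1-\eps}$. So $d=1$ by~\eqref{e:dense}, that is, $\alpha\in\cl(a\beta)$. Now (1) gives $\cl(a\beta)=\cl(a\alpha\beta)=\cl(a\alpha)$.

(3) If $\beta\ne\beta'$ are two such points, then $\beta'\in\cl(a\beta)$ by~(2). Hence $\beta\not\equiv_a\beta'$ by Lemma~\ref{l:shift}(2) with $j=1$.

(4) The empty tuple has empty closure by homogeneity. By (3), each new entry adds at most $n^\eps$ points to the closure. Finally, $|a|\le m\le n^\eps$.
\end{proof}

A tuple $x$ is {\it $a$-independent} if $x_i\notin\cl(ax_{<i})$ for all $i$. By statements (1) and~(2), for any set $Y$ of at most $m-3-|a|$ points, the map $B\mapsto Y\cap\cl(aB)$ is the closure operator of a matroid on~$Y$. Consequently, $a$-independence is preserved by permuting the entries, and an $a$-independent tuple with entries in $\cl(ab)$ has length at most~$|b|$. Moreover, if $x$ is $a$-independent, then
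\begin{equation}\label{e:meet}
\cl(ax_{\le i})\cap\cl(ax_{\ge i})=\cl(ax_i).
\end{equation}
Indeed, suppose that $\beta$ belongs to the left-hand side but not to the right-hand side. Take the largest $h<i$ with $\beta\in\cl(ax_h\ldots x_i)$. Then $x_h\in\cl(ax_{h+1}\ldots x_i\beta)\subset\cl(ax_{\ge h+1})$, which contradicts independence.

By statement~(4), a nontrivial fiber is never contained in a closure. Thus any product of fibers from $\Phi_a$ contains an $a$-independent tuple, and any fiber from $\Phi_a$ contains a fiber from~$\Phi_{ab}$.

Two fibers $\Gamma,\Delta\in\Phi_a$ are {\it linked} if $\cl(a\gamma)$ meets $\Delta$ for some $\gamma\in\Gamma$. By statement~(2), this holds exactly when some $a$-type is the graph of a bijection $\Gamma\to\Delta$. It then holds for every $\gamma\in\Gamma$, and linkage is an equivalence relation on~$\Phi_a$.

\begin{lemma}\label{l:rigid}
Let $a,u,v$ be short tuples with $u\equiv_a v$ and $\cl(au)=\cl(av)$. Then $u=v$.
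\end{lemma}

\begin{proof}
Put $F=\cl(au)$. By (T2), for each $\alpha\in F$ there is a unique point $\sigma(\alpha)$ with $u\alpha\equiv_a v\sigma(\alpha)$, and it lies in $\cl(av)=F$. By symmetry, $\sigma$ is a permutation of~$F$. It fixes $\cl(a)$ pointwise and takes $u$ to~$v$. If $x$ is a tuple of points of $F$ with $|x|\le|u|$, then $ux\equiv_a vy$ for some $y$, and necessarily $y=\sigma(x)$. Thus $x\equiv_a\sigma(x)$.

Suppose that $\sigma$ moves a point $\alpha_0$, and put $\alpha_i=\sigma^i(\alpha_0)$. None of these points lies in $\cl(a)$. Take the least $j$ with $\alpha_j\in\cl(a\alpha_0\ldots\alpha_{j-1})$. The tuple $(\alpha_0,\ldots,\alpha_{j-1})$ is $a$-independent, so $1\le j\le|u|$, and therefore
$$
(\alpha_0,\ldots,\alpha_{j-1})\equiv_a(\alpha_1,\ldots,\alpha_j).
$$
If $\alpha_0,\ldots,\alpha_j$ are distinct, this contradicts Lemma~\ref{l:shift}(2). Otherwise $\alpha_j=\alpha_0$ and $j\ge2$, which contradicts Lemma~\ref{l:shift}(1). So $\sigma$ is the identity.
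\end{proof}

\section{Flags and unlinked fibers}\label{s:flags}

Fix a short tuple $a$ and a fiber $\Delta\in\Phi_a$. For a tuple $b$ of points of $\Delta$, denote by $k(b)$ the number of fibers from $\Phi_{ab}$ contained in~$\Delta$. Denote by $l(b)$ the number of linkage classes into which these fibers fall. Both numbers are positive, and by (T2) they depend only on the $a$-type of~$b$. Let $t_j$ be the number of $a$-types of $a$-independent tuples in~$\Delta^j$.

The next lemma says that, on average, $l(b)$ is at least the square root of~$k(b)$. The reason is that an independent tuple is determined by two opposite flags of closed sets.

\begin{lemma}\label{l:flags}
Let $j\ge 1$ and $|a|+j\le m/10$. For any real $p,q\ge0$ there is a tuple $b$ of fewer than $j$ points of $\Delta$ such that
$$
k(b)^p\,l(b)^q\ge t_j^{(p+q/2)/j}.
$$
\end{lemma}

\begin{proof}
In this proof all tuples $b,x,y$ are $a$-independent and have entries in $\Delta$, and ``type'' means $a$-type. Let $T$ contain one tuple from each type of length~$j$, so $|T|=t_j$. For $x$ of length $j$ put
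$$
K(x)=\prod_{i=1}^{j}k(x_{<i})\quad\text{and}\quad L(x)=\prod_{i=1}^{j}l(x_{<i}).
$$
We will show that
\begin{equation}\label{e:kraft}
\sum_{x\in T}\frac1{K(x)}=1\quad\text{and}\quad\sum_{x\in T}\frac1{L(x)L(x^*)}\le1.
\end{equation}
This suffices. By the inequality of arithmetic and geometric means, the geometric means over $T$ of $K(x)$ and of $L(x)L(x^*)$ are then at least~$t_j$. Reversal permutes the types, so the geometric mean of $L(x)$ is at least $t_j^{1/2}$. Hence $K(x)^pL(x)^q\ge t_j^{p+q/2}$ for some $x$, and one of the tuples $x_{<i}$ can be taken as~$b$.

The type of $b$ has exactly $k(b)$ extensions to a type of length $|b|+1$, one for each nontrivial $ab$-fiber in~$\Delta$. The first relation in~\eqref{e:kraft} follows by induction on the length, as in the Kraft inequality.

For the second relation, {\it mark} $l(b)$ of the extensions of each type, so that the corresponding fibers represent all the linkage classes. By (T2), this property does not depend on the choice of $b$ in its type. Call $x$ {\it normal} if the types of all $x_{\le i}$ with $i\ge 1$ are marked. The same induction gives
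\begin{equation}\label{e:normal}
\sum_{x\in T,\ x\text{ normal}}\frac1{L(x)}=1.
\end{equation}

For each $x\in\Delta^j$ there is a normal tuple $\widehat x$ such that
\begin{equation}\label{e:hat}
\cl(a\widehat x_{\le i})=\cl(ax_{\le i}),\qquad i=1,\ldots,j.
\end{equation}
Indeed, suppose that $b=\widehat x_{<i}$ has been chosen. The $ab$-fiber of $x_i$ is nontrivial and is linked with a marked one. Let $\widehat x_i$ be the point of the latter that lies in $\cl(abx_i)$. Then \eqref{e:hat} holds by Lemma~\ref{l:closure}(1),(2). By Lemma~\ref{l:closure}(1) and~\eqref{e:hat}, we also have $L(\widehat x)=L(x)$.

In view of~\eqref{e:normal}, it remains to check that $x\in T$ is determined by the types of $\widehat x$ and~$\widehat{x^*}$. Let $x,y\in T$, put $u=\widehat{x^*}$ and $v=\widehat{y^*}$, and assume that $\widehat x\equiv_a\widehat y$ and $u\equiv_a v$. By (T2) there are tuples $y'$ and $v'$ with
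$$
\widehat y\,y\,v\equiv_a\widehat x\,y'\,v'.
$$
Equalities between closures are determined by types. So \eqref{e:hat} gives
$$
\cl(ay'_{\le i})=\cl(ax_{\le i})\quad\text{and}\quad\cl(av'_{\le i})=\cl(a(y'^*)_{\le i})
$$
for all~$i$. Taking $i=j$, we obtain $\cl(av')=\cl(ax)=\cl(au)$. Since $v'\equiv_a u$, Lemma~\ref{l:rigid} yields $v'=u$. Therefore $\cl(ay'_{\ge i})=\cl(ax_{\ge i})$ for all $i$, and $y'_i\in\cl(ax_i)$ by~\eqref{e:meet}. Both $y'_i$ and $x_i$ lie in $\Delta$, so they are equal by Lemma~\ref{l:closure}(3). Thus $y\equiv_a y'=x$, and $x=y$.
\end{proof}

\section{Signed indistinguishing number}\label{s:signed}

\subsection{The matrix of signs}
We first choose the weights with which points will be counted.

\begin{lemma}\label{l:matrix}
There are a real $\Omega\times\Omega$ matrix $A$ and a color $Q\subset\Omega^{(2)}$ such that $A$ is constant on types, its entries lie in $[-1,1]$, it equals $1$ on $Q$, and $\|A\|^2\le n^{1+\eps}$.
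\end{lemma}

\begin{proof}
By (T2), the complex matrices that are constant on types form an algebra, and it is closed under transposition. By Lemma~\ref{l:closure}(3), we have $\cl(\alpha)=\{\alpha\}$ for every point $\alpha$. So the dimension of the algebra is $1+|\Phi_\alpha|\le1+n^\eps$.

By antisymmetry, the algebra contains a skew-symmetric matrix $S$ whose off-diagonal entries are $\pm1$. Modulo $2$, the kernel of $S$ consists of constant vectors. This gives the well-known fact that $S$ has rank at least $n-1$.

The matrix $S$ is normal, so it has at most $1+n^\eps$ distinct eigenvalues. The nonzero ones are purely imaginary and form at most $n^\eps$ conjugate pairs. Hence some nonzero eigenvalue has multiplicity $d$ with $2d\ge(n-1)n^{-\eps}$. The orthogonal projection $E$ onto its eigenspace is a polynomial in~$S$. Also, $\overline E=E^{T}$ is the projection for the conjugate eigenvalue.

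Thus $\sqrt{-1}\,(E-\overline E)$ is a real skew-symmetric matrix in the algebra. It has norm~$1$, and the sum of the squares of its entries is $2d$. Its largest entry $\mu$ therefore satisfies
$$
\mu^2\ge\frac{2d}{n(n-1)}\ge n^{-1-\eps}.
$$
Divide this matrix by $\mu$ to obtain $A$, and let $Q$ be a color on which $A$ equals~$1$.
\end{proof}

We fix $A$ and $Q$, and write $\alpha\to\beta$ if $(\alpha,\beta)\in Q$. We also fix a point $\omega$ and put
$$
\Lambda=\{\beta\in\Omega:\ \omega\to\beta\}.
$$
Since $\cl(\omega)=\{\omega\}$, we have $\Lambda\in\Phi_\omega$.

\subsection{Three points}
For a matrix with entries $\pm1$, the inner product of two columns is the number of rows that fail to distinguish them minus the number of rows that do. The inner products $g_h$ in the following proof are signed indistinguishing numbers in this sense.

\begin{lemma}\label{l:three}
Let $a$ be a short tuple, let $\Gamma$ be a union of pairwise unlinked fibers $\Gamma_i\in\Phi_a$, and let $\Delta_1,\Delta_2,\Delta_3\in\Phi_a$. For $h=1,2,3$, let $B_h$ be a $\Delta_h\times\Gamma$ matrix with entries in $[-1,1]$ that is constant on $a$-types. Suppose that
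\begin{enumerate}
\item[(1)] each column of $B_h$ has at least $n^{1-\eps}$ entries equal to $1$;
\item[(2)] each $\Delta_h\times\Gamma_i$ block of $B_h$ has norm at most $\|A\|$.
\end{enumerate}
Then the linear map $\RR^\Gamma\to\RR^{\Delta_1\times\Delta_2\times\Delta_3}$ with the matrix
$$
M(\beta_1\beta_2\beta_3,\gamma)=B_1(\beta_1,\gamma)B_2(\beta_2,\gamma)B_3(\beta_3,\gamma)
$$
is injective.
\end{lemma}

\begin{proof}
For $\gamma,\gamma'\in\Gamma$ put
$$
g_h(\gamma,\gamma')=\sum_{\beta\in\Delta_h}B_h(\beta,\gamma)B_h(\beta,\gamma').
$$
By (T2), this number depends only on the $a$-type of $(\gamma,\gamma')$. Let $\gamma\ne\gamma'$ and $\gamma'\in\Gamma_i$. Then $\gamma'\notin\cl(a\gamma)$. If $\gamma\in\Gamma_i$, this follows from Lemma~\ref{l:closure}(3), and otherwise it holds because the fibers are unlinked. So $g_h(\gamma,\cdot)$ is constant on the set $[\gamma']_{a\gamma}\subset\Gamma_i$, which has at least $n^{1-\eps}$ points. The $\gamma$th column of $B_h$ has squared length at most $n$, and hence by~(2),
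$$
n^{1-\eps}\,g_h(\gamma,\gamma')^2\le\sum_{\gamma''\in\Gamma_i}g_h(\gamma,\gamma'')^2\le\|A\|^2\,n\le n^{2+\eps}.
$$
Thus $|g_h(\gamma,\gamma')|\le n^{1/2+\eps}$, whereas $g_h(\gamma,\gamma)\ge n^{1-\eps}$ by~(1).

The entries of $M^TM$ are the products $g_1g_2g_3$. Its diagonal entries are at least $n^{3-3\eps}$. In each row, the absolute values of the other entries add up to at most $n^{5/2+3\eps}$. Since $\eps<1/12$, the matrix $M^TM$ is strictly diagonally dominant, and so it is nonsingular.
\end{proof}

\subsection{Producing new fibers}
The matrix $A$ may vanish between two given fibers. Inside $\Lambda$ we avoid this difficulty by passing through a common neighbor.

\begin{theorem}\label{t:nine}
Let $a$ be a short tuple containing $\omega$. Suppose that $\Lambda$ contains $s$ pairwise unlinked fibers from $\Phi_a$. Then for any fibers $\Delta_1,\ldots,\Delta_9\in\Phi_a$ contained in $\Lambda$, the set $\Delta_1\times\cdots\times\Delta_9$ is a union of at least $\sqrt s$ distinct $a$-types.
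\end{theorem}

\begin{proof}
Let $\Gamma_1,\ldots,\Gamma_s$ be the unlinked fibers. We claim that for each $i$ there is a fiber $\Theta_i\in\Phi_a$ with the following properties:
\begin{enumerate}
\item[(a)] for each $\gamma\in\Gamma_i$, at least $n^{1-\eps}$ points $\theta\in\Theta_i$ satisfy $\theta\to\gamma$;
\item[(b)] for each $\theta\in\Theta_i$ and each $h$, at least $n^{1-\eps}$ points $\beta\in\Delta_h$ satisfy $\theta\to\beta$.
\end{enumerate}
Choose an $a$-independent tuple $x=\gamma\beta_1\ldots\beta_9$ in $\Gamma_i\times\Delta_1\times\cdots\times\Delta_9$. As $\omega$ occurs in $a$, the tuple $\omega x$ is independent over the empty tuple. Hence $\omega\notin\cl(x)$, and the fiber $[\omega]_x$ contains a point $\theta\notin\cl(ax)$. Since $\theta\equiv_x\omega$, we have $\theta\to\gamma$ and $\theta\to\beta_h$ for all~$h$. The tuple $x\theta$ is $a$-independent, so the fibers $[\theta]_{a\gamma}$ and $[\beta_h]_{a\theta}$ are nontrivial. By \eqref{e:dense} and (T2), the fiber $\Theta_i=[\theta]_a$ satisfies (a) and~(b).

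Now we use the following observation. If the matrix of an injective linear map is constant on $a$-types, then by (T2) the map takes the characteristic functions of distinct $a$-fibers to linearly independent functions that are constant on $a$-types. So the number of fibers in the domain is a lower bound for the number of $a$-types in the set on which the images are defined.

Suppose first that at least $\sqrt s$ of the fibers $\Theta_i$ are pairwise unlinked. Apply Lemma~\ref{l:three} to their union, with $B_h(\beta,\theta)=A(\theta,\beta)$. Condition~(1) of the lemma holds by~(b). It follows that $\Delta_1\times\Delta_2\times\Delta_3$ contains at least $\sqrt s$ distinct $a$-types. By (T1), so does $\Delta_1\times\cdots\times\Delta_9$.

Otherwise there is a set $I$ of at least $\sqrt s$ indices such that the fibers $\Theta_i$, $i\in I$, are all linked. Let $\Theta$ be one of them, and let $f_i:\Theta\to\Theta_i$ be a bijection whose graph is an $a$-type. Put $\Gamma=\bigcup_{i\in I}\Gamma_i$ and
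$$
B(\theta,\gamma)=A(f_i(\theta),\gamma),\qquad\theta\in\Theta,\ \gamma\in\Gamma_i,\ i\in I.
$$
This matrix is constant on $a$-types by (T1) and (T2), and its blocks are submatrices of $A$ up to the order of rows. By~(a), Lemma~\ref{l:three} applies with $B_1=B_2=B_3=B$ and gives an injection $\varphi:\RR^\Gamma\to\RR^{\Theta^3}$. By~(b), the same lemma applied to the single fiber $\Theta$ gives injections
$$
\psi_h:\RR^\Theta\to\RR^{\Delta_{3h-2}\times\Delta_{3h-1}\times\Delta_{3h}},\qquad h=1,2,3.
$$
The map $(\psi_1\otimes\psi_2\otimes\psi_3)\circ\varphi$ from $\RR^\Gamma$ to $\RR^{\Delta_1\times\cdots\times\Delta_9}$ is injective. Its matrix is constant on $a$-types by (T1) and (T2). Hence $\Delta_1\times\cdots\times\Delta_9$ contains at least $|I|\ge\sqrt s$ distinct $a$-types.
\end{proof}

\begin{corollary}\label{c:split}
Under the hypothesis of Theorem~\ref{t:nine}, let $\Sigma\subset\Lambda$ be a union of $k\ge1$ fibers from $\Phi_a$. Then there is a tuple $b$ of at most $8$ points of $\Sigma$ such that $\Sigma$ contains at least $k\,s^{1/18}/9$ fibers from $\Phi_{ab}$.
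\end{corollary}

\begin{proof}
Let $\kappa$ be the largest number of nontrivial $ab$-fibers in $\Sigma$, taken over all such tuples~$b$. The set $\Sigma$ is disjoint from $\cl(a)$. By Lemma~\ref{l:closure}(3), each entry of $b$ adds at most $\kappa$ points of $\Sigma$ to the closure. So $\Sigma$ is a union of at most $9\kappa$ distinct $ab$-fibers. Choosing the entries one at a time, we see that $\Sigma^9$ contains at most $(9\kappa)^9$ distinct $a$-types. By Theorem~\ref{t:nine}, it contains at least $k^9\sqrt s$ of them.
\end{proof}

\section{Growth of the number of fibers}\label{s:growth}

A pair $(a,\Delta)$ is {\it admissible} if $a$ is a short tuple containing $\omega$, and $\Delta\in\Phi_a$ is contained in~$\Lambda$. For such a pair we use the notation of Section~\ref{s:flags}, and for $|a|+j\le m/10$ we put
$$
N_j=N_j(a,\Delta)=\max\{k(b):\ b\in\Delta^j\}.
$$
Every nontrivial fiber contains a nontrivial fiber over any longer tuple. So $k(b)$ does not decrease when $b$ is extended, and $k(b)\le N_j$ whenever $|b|\le j$.

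\begin{lemma}\label{l:basic}
Let $(a,\Delta)$ be admissible and $|a|+j+s\le m/10$. Then
$$
j+1\le N_j\le n^\eps\quad\text{and}\quad t_{j+s}\ge N_j^{\,s}.
$$
\end{lemma}

\begin{proof}
The upper bound follows from~\eqref{e:dense}. For the lower bound, take distinct points $\gamma,\gamma'$ in a nontrivial $ab$-fiber $\Gamma\subset\Delta$. By (T2), there is $\gamma''\in\Gamma$ with $(\gamma,\gamma')\equiv_{ab}(\gamma'',\gamma)$. By antisymmetry, $\gamma'$ and $\gamma''$ lie in distinct $ab\gamma$-fibers. Both fibers are nontrivial by Lemma~\ref{l:closure}(3). Thus $k(b\gamma)\ge k(b)+1$, and $N_j\ge j+1$ by induction.

Now let $b\in\Delta^j$ and $k(b)=N_j$. Replace $b$ by a maximal $a$-independent subtuple, and extend the latter to an $a$-independent tuple in $\Delta^j$. This does not decrease $k(b)$, so we may assume that $b$ is $a$-independent. Each of the $N_j^{\,s}$ products of $s$ nontrivial $ab$-fibers in $\Delta$ contains an $ab$-independent tuple~$x$. The resulting tuples $bx$ are $a$-independent and have distinct $a$-types.
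\end{proof}

Put $j_0=9^{134}$ and $j_1=101^{600}j_0$.

\begin{lemma}\label{l:power}
Let $(a,\Delta)$ be admissible, $j\ge j_0$ and $|a|+101j\le m/10$. Then $N_{101j}\ge N_j^{1.01}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:basic}, we have $t_{100j}\ge N_j^{99j}$. Lemma~\ref{l:flags} with $p=1$ and $q=1/18$ gives a tuple $b$ of fewer than $100j$ points of $\Delta$ such that
$$
k(b)\,l(b)^{1/18}\ge N_j^{(99/100)(37/36)}=N_j^{1.0175}.
$$
Apply Corollary~\ref{c:split} to the tuple $ab$ and the set $\Sigma=\Delta\setminus\cl(ab)$, with $k=k(b)$ and $s=l(b)$. We obtain $N_{101j}\ge N_j^{1.0175}/9$. Finally, $N_j^{0.0075}\ge9$ because $N_j>j\ge j_0$.
\end{proof}

Lemma~\ref{l:power} multiplies the number of fixed points by a constant. By passing to a smaller fiber we obtain a statement in which this number grows only additively.

\begin{theorem}\label{t:square}
Let $(a,\Delta)$ be admissible and $|a|+3j_1\le m/10$. Then there is an admissible pair $(a',\Delta')$ such that
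$$
|a'|\le|a|+2j_1\quad\text{and}\quad N_{j_0}(a',\Delta')\ge N_{j_0}(a,\Delta)^2.
$$
\end{theorem}

\begin{proof}
Put $N=N_{j_0}(a,\Delta)$. Since $1.01^{600}>216$, applying Lemma~\ref{l:power} $600$ times gives $N_{j_1}\ge N^{216}$. Hence $t_{2j_1}\ge N^{216j_1}$ by Lemma~\ref{l:basic}. By Lemma~\ref{l:flags} with $p=0$ and $q=1$, there is a tuple $b$ of fewer than $2j_1$ points of $\Delta$ with
$$
l(b)\ge t_{2j_1}^{1/(4j_1)}\ge N^{54}.
$$
Put $a'=ab$, and take any $\Delta'\in\Phi_{a'}$ contained in~$\Delta$. Corollary~\ref{c:split}, applied to $a'$ and $\Sigma=\Delta'$ with $k=1$ and $s=l(b)$, yields
$$
N_{j_0}(a',\Delta')\ge N_8(a',\Delta')\ge N^3/9\ge N^2.\qedhere
$$
\end{proof}

\section{The proofs of Theorems~\ref{t:main}, \ref{t:drop} and Corollary~\ref{c:factor}}\label{s:proofs}

\subsection{Proof of Theorem~\ref{t:drop}}
Put $c=80j_1$. Choose $n_0\ge4$ so that $\lceil c\log\log n\rceil\le n^\eps$ for all $n\ge n_0$. After discarding the colors of longer tuples, we may assume that $m=\lceil c\log\log n\rceil$. Suppose that the required fiber does not exist. Then $\X$ satisfies~\eqref{e:dense}, and so all the assumptions of Section~\ref{s:dense} hold.

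The pair $(\omega,\Lambda)$ is admissible, and $N_{j_0}(\omega,\Lambda)\ge2$. Put $r=\lceil\log\log n\rceil$. We have
$$
1+2j_1(r-1)+3j_1\le4j_1r\le8j_1\log\log n\le m/10.
$$
So Theorem~\ref{t:square} can be applied $r$ times in succession, starting with $(\omega,\Lambda)$. This gives an admissible pair $(a,\Delta)$ with
$$
N_{j_0}(a,\Delta)\ge2^{2^r}\ge n,
$$
which contradicts Lemma~\ref{l:basic}.\qed

\subsection{Proof of Theorem~\ref{t:main}}
For real $x\ge2$, let $F(x)$ be the largest $m$ for which there is a homogeneous antisymmetric $m$-scheme without matchings whose degree lies in $[2,x]$. This number is finite by~\eqref{e:log}, and $m(n)\le F(n)+1$. We claim that
\begin{equation}\label{e:rec}
F(x)\le F(x^{12/13})+c\log\log x,\qquad x\ge n_0^{2}.
\end{equation}
Let $\X$ be such an $m$-scheme of degree $n\le x$. If $n\le x^{12/13}$ or $m<c\log\log n$, then $m$ is at most the right-hand side of~\eqref{e:rec}. Otherwise $n\ge n_0$, and we take $a$ and $\Delta$ from Theorem~\ref{t:drop}. The residue of $\X$ at $(a,\Delta)$ is a homogeneous antisymmetric $(m-|a|)$-scheme without matchings, and its degree lies in $[2,x^{12/13}]$. So $m-|a|\le F(x^{12/13})$, which proves~\eqref{e:rec}.

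Each application of~\eqref{e:rec} decreases $\log\log x$ by $\log(13/12)$. After $O(\log\log n)$ applications, starting with $x=n$, the argument of $F$ drops below $n_0^2$. Therefore $F(n)=O((\log\log n)^2)$.\qed

\subsection{Proof of Corollary~\ref{c:factor}}
Let $p$ be the characteristic of $\FF_q$. Berlekamp's deterministic polynomial-time reduction~\cite{Be} leaves us with polynomials of degree at most $n$ that split into distinct linear factors over~$\FF_p$. Let $f$ be such a polynomial of degree $d$, and let $1<m\le d$.

We use the following result \cite[Section~3 and Lemma~9]{IKS}. Under GRH, in time $(d^{\,m}\log p)^{O(1)}$ the algorithm of that paper either finds a nontrivial factor of $f$, or terminates with a homogeneous antisymmetric $m$-scheme without matchings on the roots of~$f$.

Take $m=\lceil C(\log\log d)^2\rceil$ for a sufficiently large absolute constant $C$. For large $d$, Theorem~\ref{t:main} excludes the second outcome. For bounded $d$, the bound~\eqref{e:log} allows a bounded~$m$. Fewer than $d$ splittings factor $f$ completely.\qed

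\begin{thebibliography}{99}

\bibitem{Ar}
M.~Arora, {\em Extensibility of association schemes and GRH-based deterministic polynomial factoring}, Ph.D. thesis, Universit\"at Bonn, 2013.

\bibitem{AIKS}
M.~Arora, G.~Ivanyos, M.~Karpinski, N.~Saxena, {\em Deterministic polynomial factoring and association schemes}, LMS J. Comput. Math., {\bf 17} (2014), 123--140; {\tt arXiv:1205.5653}.

\bibitem{B}
L.~Babai, {\em On the order of uniprimitive permutation groups}, Annals of Math., {\bf 113} (1981), 553--568.

\bibitem{Be}
E.~R.~Berlekamp, {\em Factoring polynomials over large finite fields}, Math. Comp., {\bf 24} (1970), 713--735.

\bibitem{Ev}
S.~Evdokimov, {\em Factorization of polynomials over finite fields in subexponential time under GRH}, Proc. ANTS-I, Lecture Notes in Comput. Sci., {\bf 877} (1994), 209--219.

\bibitem{Gu}
Y.~Guan, {\em Factoring polynomials and Gr\"obner bases}, Ph.D. thesis, Clemson University, 2009.

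\bibitem{G17}
Z.~Guo, {\em $\mathcal P$-schemes and deterministic polynomial factoring over finite fields}, Ph.D. thesis, Caltech, 2017; {\tt arXiv:1706.10028}.

\bibitem{G20}
Z.~Guo, {\em Factoring polynomials over finite fields with linear Galois groups: an additive combinatorics approach}, Proc. MFCS 2020, LIPIcs, {\bf 170} (2020); {\tt arXiv:2007.00512}.

\bibitem{IKS}
G.~Ivanyos, M.~Karpinski, N.~Saxena, {\em Schemes for deterministic polynomial factoring}, Proc. ISSAC 2009, 191--198. Statements are numbered as in {\tt arXiv:0804.1974}.

\bibitem{MP}
M.~Muzychuk, I.~Ponomarenko, {\em On pseudocyclic association schemes}, {\tt arXiv:0910.0682} (2009).

\bibitem{O}
OpenAI, {\em Deterministic polynomial factorization over prime fields}, preprint, October 2026, {\tt github.com/openai/math}.

\bibitem{P}
I.~Ponomarenko, {\em Bases of schurian antisymmetric coherent configurations and isomorphism test for schurian tournaments}, arXiv preprint, August 2011.

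\end{thebibliography}
\end{document}
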